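\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title{Multigrid Monte Carlo for Interacting Fields:\\ Grid-Independent Convergence for $\Phi^4_2$ and $\Phi^4_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
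\maketitle

\begin{abstract}
\noindent
Markov chain simulations of random fields slow down as the grid is refined. Multigrid Monte Carlo (MGMC) was invented to remove this effect in quantum field theory, but its convergence theory covers only Gaussian, that is non-interacting, fields. We prove that the MGMC W-cycle has a grid-independent spectral gap for the renormalised $\phi^4$ theory in two and three dimensions. The result holds at every coupling in every finite volume, and uniformly in the volume throughout the high-temperature phase. The cost of a cycle is linear in the number of unknowns, so in equilibrium the cost of an effectively independent sample is of optimal order. The targets are far from log-concave, and in three dimensions their continuum limit is singular with respect to the free field. In contrast to the Gaussian case, the choice of cycle matters: we prove that in three dimensions the spectral gap of the V-cycle tends to zero. The analysis rests on a multilevel Poincar\'e inequality, which we derive from new scale-by-scale estimates for the Hessian of the renormalised action. It also covers Bayesian inverse problems with Gaussian or $\phi^4$ priors and bounded nonlinear observation operators.
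\end{abstract}
\textbf{MSC classes:} 60J22, 60G60, 65C05, 65N55, 81T08, 81T25

\section{Introduction}
Non-Gaussian random fields are the basic objects of Euclidean quantum field theory and statistical mechanics, and they arise as posteriors in nonlinear inverse problems. They are usually simulated by running a Markov chain on a grid of spacing $\eps$. For chains with local updates, the number of sweeps needed to decorrelate the field typically grows like $\eps^{-2}$. This \emph{critical slowing down} is one of the main obstacles to computing continuum limits.

The standard test case is the $\phi^4$ model. In dimensions $d=2,3$ it has non-Gaussian continuum limits, called $\Phi^4_2$ and $\Phi^4_3$. To obtain them, the mass parameter has to be sent to $-\infty$ as $\eps\to0$, so the action becomes less and less convex. Moreover, $\Phi^4_3$ is singular with respect to the Gaussian free field \cite{BG}. As shown by Hairer \cite{FP}, it is even singular with respect to its own translates by smooth functions.

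\paragraph{Multigrid Monte Carlo.}
The MGMC method of Goodman and Sokal \cite{GS} resamples the field along the basis functions of a hierarchy of coarser grids. For a Gaussian target, the mean of the chain follows the multigrid iteration for a linear system, and multigrid theory yields a grid-independent rate \cite{GS,FoxP}. Kazashi, M\"uller and Scheichl \cite{KMS} give a detailed analysis of this case, extend it to linear Bayesian inverse problems, and leave non-Gaussian priors and nonlinear observations open. For such targets the link to a linear solver is lost. For $\Phi^4_3$ there is also a reason to expect failure, since a coarse level correction is essentially a translation by a smooth function.

\paragraph{Key achievements.}
We show that MGMC nevertheless eliminates critical slowing down in the continuum limit of the $\phi^4$ model. With $L=\log_2(1/\eps)$, our contributions are the following.
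\begin{enumerate}
\item A lower bound on the spectral gap of the W-cycle in $d=2,3$ which depends only on the renormalised parameters and on an upper bound for the susceptibility (Theorem~\ref{thm:main}). The coupling need not be small, and one pre- and one post-smoothing sweep suffice.
\item Grid-independent autocorrelation times and Monte Carlo errors for all square-integrable observables, at linear cost per cycle (Corollary~\ref{cor:opt}).
\item A proof that the V-cycle is \emph{not} grid-independent in $d=3$. Its relaxation time lies between $cL/\log(1+L)$ and $CL^6$ (Theorem~\ref{thm:V}).
\item Grid-independent convergence for posteriors with bounded nonlinear observation operators (Theorem~\ref{thm:Bayes}).
\end{enumerate}
The intuition in $d=3$ is that each of the $L$ length scales resists a smooth translation by a fixed amount. The V-cycle has to move a coarse mode against all these scales at once. The W-cycle lets the intermediate scales relax between its visits to the coarse level.

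\paragraph{Relationship to previous work.}
For interacting models, MGMC has been studied numerically and heuristically. The experiments in \cite{GS} show only a constant gain for a $\phi^4$ model near its phase transition, and for two-dimensional $\sigma$-models the slowing down is reduced but not removed \cite{MPS}. On the other hand, the method was observed to overcome slowing down in the continuum limit of quantum mechanical path integrals \cite{JS}. Grabenstein and Pinn \cite{GP} predict slowing down whenever the mean energy of a translation contains a mass term. In $\Phi^4_3$ this term is of order $L$. Our results confirm the prediction for the V-cycle and show that the W-cycle escapes it.

Dimension-free rates for the random-scan Gibbs sampler are known under strong log-concavity \cite{ALZ}. Bounds under weaker isoperimetric assumptions \cite{GDK,LO} depend on the dimension. The dimension-free spectral gap of the preconditioned Crank--Nicolson method \cite{HSV} requires a density with respect to a Gaussian reference measure in the continuum limit. The closest result to ours is that of Bauerschmidt and Dagallier \cite{BD}, who prove a log-Sobolev inequality for $\Phi^4_2$ and $\Phi^4_3$ under the same assumption on the susceptibility. It controls the Langevin dynamics in continuous time, where one unit of time corresponds to about $\eps^{-2}$ local sweeps. We are not aware of an earlier Markov chain for either model which is proved to combine linear cost per step with a grid-independent spectral gap.

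From \cite{BD} we take the idea of combining a renormalisation flow with the correlation inequality of Ding, Song and Sun \cite{DSS} and the skeleton inequalities of \cite{BFS}. We use the flow in the form of stochastic localisation \cite{El,CE,BBD}. Bounding the gap of a Gibbs sampler by solving a divergence equation is the approach of Kook and Vempala \cite{KV} for convex bodies. It is also the counterpart of the stable decompositions in subspace correction theory \cite{Xu}, where the stabilising effect of the W-cycle is classical \cite{Va}. The main new ingredients are the Hessian estimates in Proposition~\ref{prop:hess} and the regularity result in Proposition~\ref{prop:reg}.

\paragraph{Structure.}
Section~\ref{sec:setting} introduces the target and the grid hierarchy. Section~\ref{sec:methods} describes the algorithm and its cost. The convergence theory is in Section~\ref{sec:theory}, and Section~\ref{sec:conclusion} discusses what remains open. The longer proofs are given in the appendices.

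\section{Problem setting}\label{sec:setting}
\subsection{The renormalised $\phi^4$ model}
Let $d\in\{2,3\}$, let $R\ge2$ be an even integer and let $L\ge1$. For $0\le\ell\le L$ put $h_\ell=2^{-\ell}$ and let $\Lambda_\ell=(h_\ell\mathbb Z/R\mathbb Z)^d$ be the periodic grid with $n_\ell=(R/h_\ell)^d$ nodes. We write $\eps=h_L$, $\Lambda=\Lambda_L$ and $H=\R^\Lambda$. Integrals over $\Lambda$ stand for the sums $\int f=\eps^d\sum_xf(x)$. They define the inner product $(f,g)$, the norms $|f|_p$ and the convolution $f\star g$. We set $\delta_x=\eps^{-d}1_{\{x\}}$ and $\Delta f(x)=\eps^{-2}\sum_{y\sim x}(f(y)-f(x))$. The free propagator is $C_t=(-\Delta+t)^{-1}\delta_0$.

Given $\lambda>0$ and $\mu\in\R$, the target distribution is $\pi(d\phi)\propto e^{-U(\phi)}d\phi$, where
\begin{equation}\label{eq:U}
U(\phi)=\frac12(\phi,-\Delta\phi)+\int\Big(\frac\lambda4\phi^4+\frac{\mu+a}2\phi^2\Big),\qquad a=-3\lambda C_1(0)+6\lambda^2|C_1|_3^3 .
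\end{equation}
This is the usual renormalisation, in the normalisation of \cite{BD}. In $d=3$ the two terms of $a$ are of size $\eps^{-1}$ and $L$. The Hessian of $U$ is $-\Delta+W$, where $W$ is multiplication by
\begin{equation}\label{eq:W}
W_x=3\lambda\phi(x)^2+\mu+a .
\end{equation}
We write $\E$ for the expectation, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\pi)$.

\begin{assumption}\label{ass}
The susceptibility $\chi=\int\E[\phi(0)\phi(x)]\,dx$ satisfies $\chi\le\bar\chi$.
\end{assumption}

\begin{rem}
For all $\lambda$, $\mu$ and $R$, Assumption~\ref{ass} holds with $\bar\chi$ independent of $L$. The high-temperature phase $\mu>\mu_c(\lambda)$ is defined by the property that $\bar\chi$ can also be chosen independently of $R$. See \cite[Section~1]{BD} and the references there.
\end{rem}

The notation $A\lesssim B$ means $A\le CB$ with a constant that depends only on $\lambda$, $\mu$ and $\bar\chi$. In particular, it never depends on $L$ or $R$.

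\subsection{Grid hierarchy}
For $z\in\Lambda_\ell$ let $\psi_{\ell,z}(x)=\prod_{j=1}^d(1-|x_j-z_j|/h_\ell)_+$, $x\in\Lambda$, be the multilinear hat function, with distances measured on the torus. These functions span nested spaces $V_0\subset\dots\subset V_L=H$. Let $\cI_\ell$ be the orthogonal projection of $H$ onto $V_\ell$, and let $\cI_{-1}=0$.

\begin{lem}\label{lem:fe}
If $w=\sum_zs_z\psi_{\ell,z}$, then $3^{-d}h_\ell^d\sum_zs_z^2\le|w|_2^2\le h_\ell^d\sum_zs_z^2$ and $(w,-\Delta w)\lesssim4^\ell|w|_2^2$. Every $w\in H$ satisfies $|w-\cI_\ell w|_2\lesssim4^{-\ell}|\Delta w|_2$.
\end{lem}
\noindent\textit{Proof.} See Appendix~\ref{app:fe}.\medskip

We colour the nodes $z\in\Lambda_\ell$ with $2^d$ colours according to the parities of the coordinates of $z/h_\ell$. The hat functions of colour $i$ span a subspace $V_{\ell,i}$, and $V_\ell=\bigoplus_iV_{\ell,i}$.

\section{Methods}\label{sec:methods}
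\subsection{Random smoother}
The \emph{heat-bath update} along a subspace $V\subset H$ replaces $\phi$ by $\phi+w$, where $w\in V$ is drawn from the density proportional to $e^{-U(\phi+w)}$. The supports of two hat functions of the same colour are at least $2\eps$ apart. For $V=V_{\ell,i}$ the coefficients of $w$ are therefore independent, and each has a density of the form $e^{-p(s)}$ with a quartic polynomial $p$. Updating the colours in turn is thus an ordinary Gibbs sweep over the nodes of level $\ell$.

\subsection{Multigrid Monte Carlo}
Alg.~\ref{alg} is the method of \cite{GS} with multilinear prolongation. The V-cycle has $\gamma_\ell=1$ for all $\ell$. The W-cycle has $\gamma_\ell=2$ for $1\le\ell<L$ and $\gamma_L\in\{1,2\}$. No exact sampler is needed on the coarsest level.

\begin{algorithm}[ht]
\caption{Multigrid Monte Carlo update of the field $\phi$}\label{alg}
\begin{algorithmic}[1]
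\Procedure{$\mathrm{MGMC}_\ell$}{$\phi$}
\State Apply the heat-bath updates along $V_{\ell,1},\dots,V_{\ell,2^d}$ \Comment{Pre-smoothing}
\State If $\ell>0$, repeat $\phi\gets\mathrm{MGMC}_{\ell-1}(\phi)$ a total of $\gamma_\ell$ times \Comment{Coarse level correction}
\State Apply the heat-bath updates along $V_{\ell,2^d},\dots,V_{\ell,1}$ \Comment{Post-smoothing}
\State\Return $\phi$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Cost analysis}
We count arithmetic operations and draws from one-dimensional densities $e^{-p(s)}$, with $p$ quartic, at unit cost.

\begin{thm}\label{thm:cost}
If $\gamma_\ell\le\gamma<2^d$ for all $\ell$, then $\mathrm{MGMC}_L$ can be implemented at a cost of $\mathcal O(n_L)$.
\end{thm}
\begin{proof}
As in \cite{GS}, we pass the action to the coarse levels instead of the field. Assign each site $x\in\Lambda$, together with its $d$ forward edges, to the half-open cell of $\Lambda_\ell$ containing $x$. This writes $s\mapsto U(\phi+\sum_zs_z\psi_{\ell,z})$ as a sum over cells of polynomials of degree at most four in the $2^d$ corner values. On level $\ell$ we store their $\mathcal O(n_\ell)$ coefficients and the accumulated correction.

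The density for one node is obtained from the adjacent cells. Adding a correction from $V_\ell$, whether it comes from a sweep or from the next coarser level, shifts the arguments of the polynomials. The polynomial of a cell on level $\ell-1$ is the sum of those of its $2^d$ children, composed with linear interpolation maps. One visit to level $\ell$ therefore costs $\mathcal O(n_\ell)$, and $\sum_\ell\gamma^{L-\ell}n_\ell=\mathcal O(n_L)$.
\end{proof}

\section{Theory}\label{sec:theory}
We first express Alg.~\ref{alg} through orthogonal projections in $L^2(\pi)$. Section~\ref{sec:conv} states the main theorem and reduces it to a multilevel Poincar\'e inequality, which is proved in Section~\ref{sec:mlp}. The remaining subsections treat the V-cycle, inverse problems and optimality.

\subsection{Invariance of the target distribution}
The Markov operator $P_{\ell,i}$ of the heat-bath update along $V_{\ell,i}$ is the conditional expectation given $\phi$ modulo $V_{\ell,i}$. It is the orthogonal projection of $L^2(\pi)$ onto the functions that are invariant under translations in $V_{\ell,i}$. Put $Q_{\ell,i}=I-P_{\ell,i}$ and $M_\ell=P_{\ell,2^d}\cdots P_{\ell,1}$. With $X_{-1}=I$ and $\gamma_0=1$, the Markov operator of $\mathrm{MGMC}_\ell$ is
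\begin{equation}\label{eq:X}
X_\ell=M_\ell^*X_{\ell-1}^{\gamma_\ell}M_\ell .
\end{equation}
By induction, $X_\ell$ is self-adjoint, $0\le X_\ell\le I$ and $X_\ell1=1$. The chain is therefore reversible with respect to $\pi$, and its convergence is governed by
\[
\gap(X_L)=\inf\{\langle f,(I-X_L)f\rangle:\ \E f=0,\ \|f\|=1\}.
\]

\subsection{Convergence of MGMC}\label{sec:conv}
\begin{thm}[Grid-independent convergence]\label{thm:main}
Let $d\in\{2,3\}$, $\lambda>0$ and $\mu\in\R$, and let Assumption~\ref{ass} hold. If $\gamma_\ell\ge2$ for $1\le\ell<L$, then
\[
\gap(X_L)\ge c(\lambda,\mu,\bar\chi)>0 ,
\]
where the constant is independent of $L$ and $R$.
\end{thm}

A standard W-cycle analysis would require a uniform two-grid estimate for every coarse level problem. Here these problems are conditional distributions, which depend on the current fine scales and can have deep double wells. We replace the two-grid estimates by a single inequality for the target. Let
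\[
J_\ell=L-\ell+1 .
\]

\begin{definition}[Multilevel Poincar\'e inequality]\label{def:mlp}
A distribution with a positive density on $H$ satisfies the multilevel Poincar\'e inequality with constant $K$ if
\begin{equation}\label{eq:mlp}
\Var(f)^{1/2}\le K\sum_{\ell=0}^L\sum_{i=1}^{2^d}J_\ell\,\|Q_{\ell,i}f\|\qquad\text{for all square-integrable }f ,
\end{equation}
where the variance, the norm and the projections refer to that distribution.
\end{definition}

The weights grow only with the distance from the \emph{finest} level, and this is what the W-cycle can compensate.

\begin{prop}\label{prop:cycle}
Suppose that the target satisfies \eqref{eq:mlp}. If $\gamma_\ell\ge2$ for $1\le\ell<L$, then $\gap(X_L)\ge c(1+K)^{-2}$. For arbitrary $\gamma_\ell\ge1$, $\gap(X_L)\ge c(1+K)^{-2}L^{-6}$. Here $c>0$ is an absolute constant.
\end{prop}
\begin{proof}
Let $\E f=0$. Starting from $g_L=f$, define for $\ell=L,\dots,0$
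\[
g_\ell'=M_\ell g_\ell,\qquad g_{\ell-1}=X_{\ell-1}^{\gamma_\ell}g_\ell',\qquad r_\ell=\langle g_\ell,(I-X_\ell)g_\ell\rangle .
\]
By \eqref{eq:X}, $r_\ell$ is a sum of two non-negative terms,
\[
r_\ell=\big(\|g_\ell\|^2-\|g_\ell'\|^2\big)+\langle g_\ell',(I-X_{\ell-1}^{\gamma_\ell})g_\ell'\rangle .
\]
By Pythagoras, the first term is the sum of the squared lengths of the $2^d$ steps leading from $g_\ell$ to $g'_\ell$. Each $P_{\ell,i}\cdots P_{\ell,1}g_\ell$ is thus within distance $(2^dr_\ell)^{1/2}$ of $g_\ell$. Since it is annihilated by $Q_{\ell,i}$, we obtain
\[
\|Q_{\ell,i}g_\ell\|^2\le2^dr_\ell,\qquad\|g_\ell-g_\ell'\|^2\le2^dr_\ell .
\]
For $s\in[0,1]$ and integer $\gamma\ge1$ we have $(1-s^\gamma)^2\le1-s^\gamma$ and $\gamma s^{2\gamma}(1-s)\le1-s^\gamma$. Applying this to $X_{\ell-1}$ and comparing with the second term gives
\[
\|g_\ell'-g_{\ell-1}\|^2\le r_\ell,\qquad r_{\ell-1}\le r_\ell/\gamma_\ell\quad(\ell\ge1),
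\]
while $g_{-1}=g_0'$. Put $g=g_{-1}$ and $\sigma_\ell=\sum_{k=0}^{\ell}r_k^{1/2}$. Then $\|g_\ell-g\|\le C\sigma_\ell$, and hence $\|Q_{\ell,i}g\|\le C\sigma_\ell$. As $\E g=0$, inequality \eqref{eq:mlp} for $g$ yields
\[
\|f\|\le\|f-g\|+\|g\|\le C(1+K)\sum_{\ell=0}^LJ_\ell\sigma_\ell .
\]
In the first case $r_k\le2^{k-L+1}r_L$, so $\sigma_\ell\le C2^{-J_\ell/2}r_L^{1/2}$ and the sum is at most $Cr_L^{1/2}$. In general $r_k\le r_L$ and the sum is at most $CL^3r_L^{1/2}$. Since $r_L=\langle f,(I-X_L)f\rangle$, both claims follow.
\end{proof}

\subsection{Multilevel Poincar\'e inequality for the $\phi^4$ model}\label{sec:mlp}
In view of Proposition~\ref{prop:cycle}, Theorem~\ref{thm:main} is a consequence of the following result.

\begin{thm}\label{thm:mlp}
Under Assumption~\ref{ass}, $\pi$ satisfies \eqref{eq:mlp} with $K\lesssim1$.
\end{thm}

To prove it, we write $f$ as the divergence of a vector field and split this field over the levels. Let $D_xF=\eps^{-d}\partial F/\partial\phi(x)$, so that $DF\in H$ is the gradient of $F$, and let $\cE(F)=\E|DF|_2^2$. For a vector field $w\in C_c^\infty(H;H)$ we set
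\[
\|w\|^2=\E|w|_2^2,\qquad\cE(w)=\int\cE(w(x))\,dx,\qquad\tn w^2=\cE(w)+\E(w,-\Delta w).
\]
The adjoint of $D$ is $D^*w=(DU,w)-\int D_xw(x)\,dx$. Integration by parts and the relation $D_yD^*w=D^*D_yw+((-\Delta+W)w)(y)$ give Bochner's identity
\[
\|D^*w\|^2=\E\iint D_xw(y)\,D_yw(x)\,dx\,dy+\E(w,(-\Delta+W)w).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bochner}
0\le\|D^*w\|^2\le\hh(w):=\tn w^2+\E\int W_x\,w(x)^2\,dx ,
\end{equation}
and $\|D^*w\|^2=\hh(w)$ if $w$ is a gradient. The form $\hh$ is that of Helffer and Sj\"ostrand \cite{HS}.

Pointwise bounds on $W_x$ are of no use, because it is unbounded above and its minimum is of order $-\eps^{-1}$ in $d=3$. However, $W_x$ oscillates rapidly as a function of $\phi$, so it is much smaller when tested against regular functions. This is the main technical result of the paper.

\begin{prop}[Hessian estimates]\label{prop:hess}
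Let Assumption~\ref{ass} hold. For all $x\in\Lambda$ and all scalar functions $u,v\in C_c^\infty(H)$:
\begin{enumerate}
\item[(a)] $\Var(v)\lesssim\cE(v)$;
\item[(b)] $-\frac12\cE(v)-CL^2\|v\|^2\le\E[W_xv^2]\le C\cE(v)+CL^2\|v\|^2$, where $C\lesssim1$;
\item[(c)] if $\frac{11}{12}L\le k\le L$, then
\[
|\E[W_xuv]|\lesssim J_k\,\big(2^k\|u\|+\cE(u)^{1/2}\big)\big(\|v\|+\eps^{1/12}\cE(v)^{1/2}\big).
\]
\end{enumerate}
\end{prop}
\noindent\textit{Proof.} See Appendix~\ref{app:hess}. Part (a) is due to \cite{BD}.\medskip

Parts (a) and (b) alone would give \eqref{eq:mlp} with $L$ in place of $J_\ell$. We remove this loss by combining (c) with the positivity of $\hh$.

\begin{prop}[Regularity]\label{prop:reg}
Let Assumption~\ref{ass} hold, and let $g\in C_c^\infty(H)$, $u=Dg$ and $f=D^*u$. Let $\Pi_k$ be the spectral projection of $-\Delta$ onto $(4^k,\infty)$, acting on the values of $u$. Then
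\[
\|u\|\lesssim\|f\|,\qquad\tn u\lesssim L\|f\|,\qquad\tn{\Pi_ku}\lesssim J_k\|f\|\quad(0\le k\le L).
\]
\end{prop}
\begin{proof}
Since $\E f=0$, part (a) gives $\|u\|^2=\langle g,f\rangle\le\Var(g)^{1/2}\|f\|\lesssim\|u\|\|f\|$, which is the first bound. Integrating (b) over $x$, we obtain for every vector field $w$
\begin{equation}\label{eq:garding}
\tfrac12\tn w^2-CL^2\|w\|^2\le\hh(w)\lesssim\tn w^2+L^2\|w\|^2 .
\end{equation}
As $\hh(u)=\|f\|^2$, the second bound follows.

Put $u^+=\Pi_ku$ and $u^-=u-u^+$. Because $\Pi_k$ commutes with $\Delta$ and with every $D_y$, these fields are orthogonal for $\|\cdot\|$, for $\cE$ and for $\tn\cdot$. If $k<\frac{11}{12}L$, then $L\le12J_k$ and the third bound follows from the second. Otherwise we expand
\[
\|f\|^2=\hh(u^+)+\hh(u^-)+2\,\E\int W_x\,u^+(x)u^-(x)\,dx .
\]
We have $\hh(u^-)\ge0$ by \eqref{eq:bochner}. Next, $2^k\|u^+\|\le\tn{u^+}$ implies $L^2\|u^+\|^2\lesssim L^44^{-k}\|f\|^2\lesssim\|f\|^2$. Hence \eqref{eq:garding} gives $\hh(u^+)\ge\frac12\tn{u^+}^2-C\|f\|^2$. By (c) and the Cauchy--Schwarz inequality in $x$, the modulus of the cross term is
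\[
\lesssim J_k\tn{u^+}\big(\|u\|+\eps^{1/12}\tn u\big)\lesssim J_k\tn{u^+}\,\|f\| ,
\]
since $\eps^{1/12}L\lesssim1$. Altogether $\tn{u^+}^2\lesssim\|f\|^2+J_k\tn{u^+}\|f\|$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mlp}]
The operator $D^*D$ is essentially self-adjoint on $C_c^\infty(H)$ \cite[Section~3.2]{BGL}, and the kernel of its closure consists of the constants. The functions $f$ of Proposition~\ref{prop:reg} are therefore dense among the functions of mean zero, and it suffices to prove \eqref{eq:mlp} for them.

For $w\in H$ put $w_\ell=(\cI_\ell-\cI_{\ell-1})w$. If $\ell\ge1$, Lemma~\ref{lem:fe} gives
$|w_\ell|_2\le|w-\cI_{\ell-1}w|_2\lesssim|\Pi_\ell w|_2+4^{-\ell}|\Delta(I-\Pi_\ell)w|_2$. Splitting the spectrum of $-\Delta$ at the points $4^k$, we get
\[
|w_\ell|_2^2\lesssim16^{-\ell}|w|_2^2+\sum_{k=0}^\ell16^{k-\ell}|\Pi_kw|_2^2 ,
\]
which is trivially true for $\ell=0$ as well. We apply this to $w=u$ and to $w=D_yu$. Proposition~\ref{prop:reg}, together with $2^k\|\Pi_ku\|\le\tn{\Pi_ku}$, $L\le J_0$ and $J_k\le(1+\ell-k)J_\ell$, yields
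\[
4^\ell\|u_\ell\|^2+\cE(u_\ell)\lesssim J_\ell^2\|f\|^2 .
\]
We also have $L^2\|u_\ell\|^2\lesssim J_\ell^2\|f\|^2$. For $\ell>L/2$ this holds because $L^2\lesssim4^\ell$. For $\ell\le L/2$ it holds because $L\le2J_\ell$ and $\|u_\ell\|\le\|u\|$.

Now write $u_\ell=\sum_iu_{\ell,i}$, where $u_{\ell,i}$ takes values in $V_{\ell,i}$. By Lemma~\ref{lem:fe} the linear maps $V_\ell\to V_{\ell,i}$ that define this splitting are uniformly bounded. With \eqref{eq:bochner}, \eqref{eq:garding} and the inverse inequality of Lemma~\ref{lem:fe},
\[
\|D^*u_{\ell,i}\|^2\le\hh(u_{\ell,i})\lesssim\cE(u_\ell)+(4^\ell+L^2)\|u_\ell\|^2\lesssim J_\ell^2\|f\|^2 .
\]
Integration by parts on each coset of $V_{\ell,i}$ shows that $P_{\ell,i}D^*u_{\ell,i}=0$. Since $u=\sum_{\ell,i}u_{\ell,i}$, we conclude that
\[
\|f\|^2=\sum_{\ell,i}\langle Q_{\ell,i}f,D^*u_{\ell,i}\rangle\lesssim\|f\|\sum_{\ell,i}J_\ell\|Q_{\ell,i}f\| .\qedhere
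\]
\end{proof}

\subsection{Slowing down of the V-cycle}
For Gaussian targets the V-cycle already converges uniformly \cite{GS,KMS}. This does not carry over to $\Phi^4_3$.

\begin{thm}\label{thm:V}
Let $d=3$, $\lambda>0$ and $\mu\in\R$, and let Assumption~\ref{ass} hold. The V-cycle satisfies
\[
L^{-6}\lesssim\gap(X_L)\lesssim\frac{\log(1+L)}L .
\]
The symmetric Gibbs sampler on the finest grid satisfies $\gap(M_L^*M_L)\lesssim\eps^2$.
\end{thm}
\noindent\textit{Proof.} The lower bound follows from Proposition~\ref{prop:cycle} and Theorem~\ref{thm:mlp}, and it also holds for $d=2$. For the upper bounds see Appendix~\ref{app:V}.

\subsection{Application to nonlinear Bayesian inverse problems}
Let $\pi$ be the prior, and suppose that we observe $y=\mathcal B(\phi)+\xi\in\R^\beta$ with $\xi\sim\mathcal N(0,\Gamma)$. The posterior is $\widetilde\pi\propto e^{-\Phi}\pi$, where $\Phi=\frac12(\mathcal B(\phi)-y)^\top\Gamma^{-1}(\mathcal B(\phi)-y)$. If $\mathcal B$ is measurable and bounded independently of the grid, then $0\le\Phi\le\bar\Phi$ with a grid-independent constant $\bar\Phi$.

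\begin{thm}\label{thm:Bayes}
Let $\pi$ be as in Theorem~\ref{thm:main}, or let it be the Gaussian prior obtained for $\lambda=0$ and $\mu>0$. Let $0\le\Phi\le\bar\Phi$. Then the W-cycle for $\widetilde\pi$, which is Alg.~\ref{alg} with $U+\Phi$ in place of $U$, has a spectral gap $\gtrsim e^{-\bar\Phi}$.
\end{thm}
\begin{proof}
In the Gaussian case $W_x=\mu$ and Proposition~\ref{prop:hess} is immediate, so in both cases $\pi$ satisfies \eqref{eq:mlp} with $K\lesssim1$. We now use the argument of Holley and Stroock \cite{HoS}. Both $\Var(f)^{1/2}$ and $\|Q_{\ell,i}f\|$ are $L^2$-distances from $f$ to spaces of functions which are the same for $\pi$ and $\widetilde\pi$. Since $d\widetilde\pi/d\pi$ varies by a factor of at most $e^{\bar\Phi}$, the posterior satisfies \eqref{eq:mlp} with constant $Ke^{\bar\Phi/2}$. It remains to apply Proposition~\ref{prop:cycle}.
\end{proof}

The update of $\widetilde\pi$ along $V_{\ell,i}$ can be realised by drawing from the prior update until a draw is accepted, with acceptance probability $e^{-\Phi}$. On average this takes at most $e^{\bar\Phi}$ trials. If $\mathcal B$ is a fixed function of finitely many linear functionals of $\phi$, these functionals can be restricted to the coarse grids, and the expected cost of a cycle remains $\mathcal O(n_L)$.

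\subsection{Optimality of MGMC}
\begin{cor}\label{cor:opt}
In the setting of Theorem~\ref{thm:main}, let $\phi^{(0)},\phi^{(1)},\dots$ be generated by the W-cycle. Let $c=c(\lambda,\mu,\bar\chi)$, and let $F\in L^2(\pi)$ be non-constant.
\begin{enumerate}
\item Each step costs $\mathcal O(n_L)$.
\item In equilibrium, the autocorrelation of $F$ at lag $s$ lies in $[0,(1-c)^s]$, and the integrated autocorrelation time is at most $2/c$.
\item If $\phi^{(0)}$ has a density $p_0\in L^2(\pi)$ with respect to $\pi$, then the density $p_m$ of $\phi^{(m)}$ satisfies $\|p_m-1\|\le(1-c)^m\|p_0-1\|$.
\item If $p_0\le\bar p$, then $N^{-1}\sum_{m=1}^NF(\phi^{(m)})$ estimates $\E F$ with a mean squared error of at most $2\bar p\Var(F)/(cN)$.
\end{enumerate}
\end{cor}
\begin{proof}
Statement 1 is Theorem~\ref{thm:cost}. Statements 2 and 3 hold because $X_L$ is self-adjoint and $0\le X_L\le1-c$ on functions of mean zero. In equilibrium, Statement 4 follows from Statement 2, and the law of the chain is at most $\bar p$ times the law of the stationary chain.
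\end{proof}

\section{Conclusion}\label{sec:conclusion}
We have shown that the grid-independent convergence of MGMC extends from Gaussian fields to the interacting theories $\Phi^4_2$ and $\Phi^4_3$, provided the W-cycle is used. In three dimensions and in a fixed volume, the work per relaxation time is of order $n_L$, whereas it is at least of order $n_L^{5/3}$ for the Gibbs sampler. The logarithmic counterterm of $\Phi^4_3$ slows down the V-cycle but not the W-cycle.

\paragraph{Future work.}
Our bounds concern the spectral gap. They give a burn-in of $\mathcal O(1+\log\|p_0\|)$ cycles for fixed accuracy, but they do not show that $\mathcal O(\log n_L)$ cycles suffice from a cold start. An entropy version of \eqref{eq:mlp} would be a natural step towards this.

The constant in Theorem~\ref{thm:main} deteriorates as $\bar\chi\to\infty$. The theorem thus concerns refinement of the grid and not the approach to the phase transition, and it is consistent with the negative findings of \cite{GS} in the latter regime. We do not know the exact order of the V-cycle gap, nor whether it is grid-independent in $d=2$. Finally, vector-valued fields would require a substitute for the correlation inequality of \cite{DSS}.

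\appendix
\section{Proof of the Hessian estimates}\label{app:hess}
Assumption~\ref{ass} is in force throughout. The parameter $t\ge1$ corresponds to the length scale $t^{-1/2}$. We put
\[
\theta(t)=\min\{1,(\eps^2t)^{-3/2}\},\qquad J(\tau)=1+\log_+\frac1{\eps^2\tau},
\]
and note that for $\tau\ge1$
\begin{equation}\label{eq:J}
\int_\tau^\infty\theta(t)^{1/2}\,\frac{dt}t\lesssim J(\tau)\lesssim L,\qquad L\tau^{-1/2}\lesssim J(\tau).
\end{equation}

\subsection{Known results used in the proof}
\paragraph{Free propagator.}
The kernel $C_t$ is non-negative and decreasing in $t$, and $|C_t|_1=1/t$. We use the standard bounds
\begin{gather}
-\partial_tC_t(0)=|C_t|_2^2\lesssim t^{-1/2}\theta(t),\qquad|C_1-C_t|_\infty\lesssim t^{1/2},\qquad C_1(x)\lesssim\frac{e^{-c|x|}}{|x|+\eps},\label{eq:free1}\\
|C_t(\cdot-y)-C_t|_1\lesssim|y|\,t^{-1/2},\qquad|C_t(\cdot-y)-C_t|_2\lesssim|y|^{1/4}.\label{eq:free2}
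\end{gather}
The $L^2$ and $L^\infty$ bounds follow from the Fourier representation. The other two follow from $C_t=\int_0^\infty e^{-ts}e^{s\Delta}\delta_0\,ds$ and the usual heat kernel estimates. In particular $|C_1|_{8/3}\lesssim1$, $|C_1|_3^3\lesssim L$ and $|\mu+a|\lesssim\eps^{-1}$. For $d=3$ one also has $|C_1|_3^3\ge cL-C$; see \cite[Section~1]{BD}.

\paragraph{Correlation inequalities.}
Let $\pi_t$ be the measure \eqref{eq:U} with $\mu$ replaced by $\mu+t-1$, and let $S_t(x)=\E_{\pi_t}[\phi(0)\phi(x)]$. Thus $\pi_1=\pi$ and $|S_1|_1=\chi$.
\begin{enumerate}
\item[(C1)] \emph{Griffiths and Lebowitz} \cite[Chapter~4]{GJ}. With $\phi_j=\phi(x_j)$ and $S_{jk}=S_t(x_j-x_k)\ge0$,
\[
0\le\Cov_{\pi_t}(\phi_1\phi_2,\phi_3\phi_4)\le S_{13}S_{24}+S_{14}S_{23}.
\]
\item[(C2)] \emph{FKG and Ding--Song--Sun} \cite{DSS}, in the form stated in \cite[Section~2]{BD}. For every $Y\in H$, the covariance of $\phi(x)$ and $\phi(y)$ under the measure proportional to $e^{(Y,\phi)}\pi_t$ lies in $[0,S_t(x-y)]$.
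\item[(C3)] \emph{Skeleton inequalities} \cite[(5.12)--(5.13)]{BFS}, see also \cite[Section~4.2]{BD}. Put $\Theta=6\lambda^2S_t^3-(3\lambda S_t(0)+a+\mu-1)\delta_0$ and $\Omega=S_t\cdot(S_t^2\star S_t^2)$, with pointwise powers. Then
\[
-54\lambda^3\,C_t\star\Omega\star S_t\le S_t-C_t-C_t\star\Theta\star S_t\le0 .
\]
\end{enumerate}

\subsection{The two-point function}
The next lemma follows the method of \cite{BFS,BD}. We include a proof because we need these particular rates.

\begin{lem}\label{lem:S}
For $t\ge1$, the difference $e_t=S_t-C_t$ satisfies $|e_t|_1\lesssim t^{-3/2}$ and $|e_t|_\infty\lesssim\theta(t)$. In particular, $|S_t|_1\le t^{-1}+Ct^{-3/2}$ and $|S_t|_2^2\lesssim t^{-1/2}\theta(t)$.
\end{lem}
\begin{proof}
Let $N(t)=\max\{|e_t|_\infty,t^{3/2}|e_t|_1\}$. Since $|e_t|_\infty\le\eps^{-3}|e_t|_1$ and $|e_t|_2^2\le|e_t|_1|e_t|_\infty$, it suffices to show that $N(t)\lesssim1$.

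Suppose first that $N(t)\le t^{1/2}$. Then $|S_t|_1\le2/t$, $|S_t|_2^2\lesssim t^{-1/2}$ and $|S_t|_{8/3}\lesssim1$. By Young's inequality, $|\Omega|_1\le|S_t|_2|S_t|_{8/3}^4\lesssim1$. Write $\Theta=6\lambda^2\Theta_0+\Theta_1$, where $\Theta_0=C_t^3-|C_t|_3^3\delta_0$ and
\[
\Theta_1=6\lambda^2(S_t^3-C_t^3)-\Big(3\lambda e_t(0)-3\lambda\big(C_1(0)-C_t(0)\big)+6\lambda^2\big(|C_1|_3^3-|C_t|_3^3\big)+\mu-1\Big)\delta_0 .
\]
The inequality $|f^3-g^3|_1\le\frac32|f-g|_\infty(|f|_2^2+|g|_2^2)$ and \eqref{eq:free1} give $|\Theta_1|_1\lesssim t^{1/2}$. Every $f\in H$ satisfies
\[
|C_t\star f\star S_t|_1\lesssim t^{-2}|f|_1,\qquad|C_t\star f\star S_t|_\infty\lesssim t^{-1/2}|f|_1 ,
\]
so $\Theta_1$ and $\Omega$ make bounded contributions to $N(t)$ in (C3). Next,
\[
C_t\star\Theta_0=\int C_t(y)^3\big(C_t(\cdot-y)-C_t\big)\,dy .
\]
By \eqref{eq:free1} and \eqref{eq:free2}, $|C_t\star\Theta_0|_1\lesssim t^{-1/2}$ and $|C_t\star\Theta_0|_2\lesssim1$. After convolution with $S_t$, the contribution of $\Theta_0$ is bounded too.

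We have shown that $N(t)\le t^{1/2}$ implies $N(t)\le K_0$, where $K_0$ depends only on $\lambda$ and $\mu$. On a fixed lattice both $tS_t$ and $tC_t$ tend to $\delta_0$, so $N(t)=o(t^{1/2})$ as $t\to\infty$. By continuity, $N(t)\le K_0$ for all $t\ge t_0:=1+K_0^2$.

Now let $1\le t\le t_0$. By (C1), $0\le-\partial_tS_t\le S_t\star S_t$. Hence $|S_t|_1\le\bar\chi$ and $|S_t|_2\le|S_{t_0}|_2+\bar\chi\int_t^{t_0}|S_r|_2\,dr$. Gronwall's lemma gives $|S_t|_2\lesssim1$, and then $|S_t-S_{t_0}|_\infty\le\int_t^{t_0}|S_r|_2^2\,dr\lesssim1$. Together with \eqref{eq:free1}, this gives $N(t)\lesssim1$.
\end{proof}

\subsection{Stochastic localisation}
Let $\phi\sim\pi$, let $B$ be an independent standard Brownian motion in $H$, and put $Y_t=(t-1)\phi+B_{t-1}$. We write $\E_t$, $\Var_t$ and $\Cov_t$ for conditioning on $(Y_s)_{s\le t}$. The conditional law of $\phi$ is proportional to $e^{(Y_t,\phi)}\pi_t$. Put
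\[
m_t(x)=\E_t\phi(x),\qquad\Sigma_t(x,y)=\Cov_t(\phi(x),\phi(y)),
\]
and let $\Sigma_t$ act on $H$ as an integral kernel. By symmetry $m_1=0$, and (C2) gives
\begin{equation}\label{eq:dss}
0\le\Sigma_t(x,y)\le S_t(x-y).
\end{equation}
For $F$ of polynomial growth, the filtering equation of stochastic localisation \cite{El,CE,BBD} states that
\begin{equation}\label{eq:filter}
d\,\E_tF=(\Cov_t(\phi,F),d\widetilde B_t),
\end{equation}
where $\widetilde B_t=Y_t-\int_1^tm_s\,ds$ is a Brownian motion. Since $Y_t/t\to\phi$, we have $\E_tF\to F$ in $L^2$ as $t\to\infty$.

\begin{lem}\label{lem:cov}
Let $F\in C_c^\infty(H)$ and $b_t=\Cov_t(\phi,F)$. Then $|b_t|_2\lesssim t^{-1}\E_t|DF|_2$.
\end{lem}
\begin{proof}
For $t\le s\le T$, the law of total covariance and \eqref{eq:filter} give $b_s=\E_sb_T+\E_s\int_s^T\Sigma_rb_r\,dr$. By \eqref{eq:dss}, the operator norm of $\Sigma_r$ is at most $|S_r|_1$. Gronwall's lemma for $s\mapsto\E_t|b_s|_2$ and Lemma~\ref{lem:S} yield
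\[
|b_t|_2\le\exp\Big(\int_t^T|S_r|_1\,dr\Big)\,\E_t|b_T|_2\lesssim\frac Tt\,\E_t|b_T|_2 .
\]
Integration by parts under the conditional law shows that $(T-1)b_T=\E_TDF-\Cov_T(DU,F)$. The last term tends to zero in $L^1$ as $T\to\infty$, and the claim follows.
\end{proof}

From now on we fix $x\in\Lambda$ and abbreviate $m_t=m_t(x)$. The rate of the quadratic variation of this martingale is
\[
q_t=|\Sigma_t(x,\cdot)|_2^2\le|S_t|_2^2\lesssim t^{-1/2}\theta(t).
\]
Let $G\in C^2(\R)$ have a bounded second derivative, and apply It\^o's formula to $G(m_t)\E_tF$. The stochastic integrals are martingales, because $\Sigma_t$, $b_t$ and $F$ are bounded and $m_t$ has all moments. The covariation term is $G'(m_t)(\Sigma_t(x,\cdot),b_t)\,dt$. Estimating it with Lemma~\ref{lem:cov}, we obtain for $1\le s\le t$
\begin{multline}\label{eq:ito}
\Big|\E\big[(G(m_t)-G(m_s))F\big]-\frac12\int_s^t\E\big[G''(m_r)q_rF\big]dr\Big|\\
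\lesssim\int_s^tr^{-5/4}\theta(r)^{1/2}\,\E\big[|G'(m_r)|\,|DF|_2\big]dr .
\end{multline}

\begin{lem}\label{lem:m}
Let $v\in C_c^\infty(H)$, $t\ge1$ and $A\ge t^{1/2}$. Then
\[
\E[m_t^2v^2]\lesssim t^{1/2}\|v\|^2+\cE(v),\qquad\E\Big[\frac{m_t^4}{1+m_t^2/A}\,v^2\Big]\lesssim t\|v\|^2+A\,\cE(v).
\]
\end{lem}
\begin{proof}
We use \eqref{eq:ito} with $s=1$ and $F=v^2$, and put $\Xi=\sup_{r\le t}\E[G(m_r)v^2]<\infty$. For $G(m)=m^2$, the Cauchy--Schwarz inequality gives $\Xi\lesssim t^{1/2}\|v\|^2+(\Xi\,\cE(v))^{1/2}$. This implies the first bound.

For $G(m)=Am^4/(A+m^2)$ we have
\[
G'(m)=\frac{2Am^3(2A+m^2)}{(A+m^2)^2},\qquad G''(m)=\frac{2Am^2(2A+m^2)}{(A+m^2)^2}+\frac{8A^3m^2}{(A+m^2)^3}.
\]
Thus $G''$ is bounded, $0\le G''\le12m^2$ and $|G'|\le4(AG)^{1/2}$. With the first bound we obtain $\Xi\lesssim t\|v\|^2+t^{1/2}\cE(v)+(A\,\Xi\,\cE(v))^{1/2}$. This implies the second.
\end{proof}

\subsection{Cancellation of the counterterm}
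To see the cancellation between $3\lambda\phi(x)^2$ and $a$, we must show that $q_t$ is close to $|C_t|_2^2$. Inequality \eqref{eq:dss} gives the upper bound. For the lower bound we combine it with the Cram\'er--Rao inequality.

\begin{lem}\label{lem:q}
Let $\rho_\tau=\int_\tau^\infty\big|q_t-|C_t|_2^2\big|\,dt$. For $\tau\ge1$ and $v\in C_c^\infty(H)$,
\[
\E[\rho_\tau v^2]\lesssim J(\tau)\|v\|^2+\tau^{-1/2}\cE(v).
\]
\end{lem}
\begin{proof}
The symmetric kernel $\mathcal K(y,z)=S_t(y-z)-\Sigma_t(y,z)$ has non-negative entries by \eqref{eq:dss}. Put $g=\delta_x+tS_t(x-\cdot)$, so that $|g|_1\lesssim1$. Then
\begin{equation}\label{eq:deficit}
0\le|S_t|_2^2-q_t\le2\int\mathcal K(x,y)S_t(x-y)\,dy\le t^{-1}(g,\mathcal Kg).
\end{equation}
Let $\psi=C_t\star g$, which is deterministic and satisfies $|\psi|_2^2\lesssim t^{-1/2}\theta(t)$. Put $\Upsilon=(\psi,DU+(t-1)\phi-Y_t)$. Integration by parts gives $\E_t\Upsilon=0$, $\E_t[(g,\phi)\Upsilon]=(g,\psi)$ and
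\[
\E_t\Upsilon^2=\E_t\big(\psi,(-\Delta+t-1+W)\psi\big)=(g,\psi)+\int(\E_tW_y-1)\psi(y)^2\,dy .
\]
The inequality $\Var_t((g,\phi)-\Upsilon)\ge0$ therefore reads
\[
(g,\Sigma_tg)\ge(g,C_t\star g)-\int(\E_tW_y-1)\psi(y)^2\,dy .
\]
By \eqref{eq:dss} and Lemma~\ref{lem:S}, $\E_t\phi(y)^2\le m_t(y)^2+S_t(0)\le m_t(y)^2+C_1(0)+C$. Hence $\E_tW_y\le3\lambda m_t(y)^2+CL$, and
\[
(g,\mathcal Kg)\lesssim|e_t|_\infty+\int\big(L+m_t(y)^2\big)\psi(y)^2\,dy .
\]
We insert this into \eqref{eq:deficit} and use $\big||S_t|_2^2-|C_t|_2^2\big|\le|e_t|_\infty(|S_t|_1+|C_t|_1)\lesssim\theta(t)/t$. Lemma~\ref{lem:m}, applied at every site $y$, then gives
\[
\E\big[\big|q_t-|C_t|_2^2\big|\,v^2\big]\lesssim\frac{\theta(t)}t\|v\|^2+t^{-3/2}\big(L\|v\|^2+\cE(v)\big).
\]
The claim follows by integrating over $t$ and using \eqref{eq:J}.
\end{proof}

\begin{lem}\label{lem:Z}
For $\tau\ge1$ put $Z_\tau=\phi(x)^2-m_\tau^2-C_\tau(0)$ and $N_\tau(v)=J(\tau)\|v\|+\tau^{-1/4}\cE(v)^{1/2}$. Then all $u,v\in C_c^\infty(H)$ satisfy
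\[
|\E[Z_\tau uv]|\lesssim N_\tau(u)N_\tau(v)+N_\tau(u)\,\cE(v)^{1/2}+\cE(u)^{1/2}N_\tau(v).
\]
\end{lem}
\begin{proof}
Take $G(m)=m^2$, $F=uv$ and $s=\tau$ in \eqref{eq:ito}, and let $t\to\infty$. Since $C_\tau(0)=\int_\tau^\infty|C_t|_2^2\,dt$, we get
\[
|\E[Z_\tau uv]|\lesssim\E[\rho_\tau|uv|]+\E\big[\zeta\,(|u||Dv|_2+|v||Du|_2)\big],\qquad\zeta=\int_\tau^\infty t^{-5/4}\theta(t)^{1/2}|m_t|\,dt .
\]
Minkowski's inequality, Lemma~\ref{lem:m} and \eqref{eq:J} give $\E[\zeta^2v^2]\lesssim N_\tau(v)^2$. Lemma~\ref{lem:q} gives $\E[\rho_\tau v^2]\lesssim N_\tau(v)^2$. The same bounds hold for $u$, and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A large field bound}
The coefficient of $\cE(v)$ in the first bound of Lemma~\ref{lem:m} is not small. The following crude estimate uses the quartic growth of $U$ to gain a small factor.

\begin{lem}\label{lem:large}
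Every $v\in C_c^\infty(H)$ satisfies $\E[\phi(x)^2v^2]\lesssim\eps^{1/3}\cE(v)+\eps^{-5/3}\|v\|^2$.
\end{lem}
\begin{proof}
Let $\|v\|=1$, and let $y$ be a site at which $\E[\phi(y)^2v^2]$ attains its maximum $\Xi$. By the Cauchy--Schwarz inequality, $\E[\phi(y)(-\Delta\phi)(y)v^2]\ge0$ and $\E[\phi(y)^4v^2]\ge\Xi^2$. Integration by parts gives $\E[\phi(y)v^2D_yU]=\eps^{-d}+2\E[\phi(y)vD_yv]$. Since $|D_yv|\le\eps^{-d/2}|Dv|_2$ and $d\le3$, we obtain
\[
\lambda\Xi^2\le\eps^{-3}+|\mu+a|\,\Xi+2\eps^{-3/2}\big(\Xi\,\cE(v)\big)^{1/2}.
\]
Hence $\Xi\lesssim\eps^{-3/2}+\eps^{-1}\cE(v)^{1/3}$. By Young's inequality, $\eps^{-1}\cE(v)^{1/3}\le\eps^{1/3}\cE(v)+\eps^{-5/3}$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Proposition~\ref{prop:hess}]
(a) By \eqref{eq:filter} and Lemma~\ref{lem:cov}, $\Var(v)=\int_1^\infty\E|\Cov_t(\phi,v)|_2^2\,dt\lesssim\cE(v)$.

(b) By \eqref{eq:U}, \eqref{eq:W} and \eqref{eq:free1}, for every $\tau\ge1$
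\begin{equation}\label{eq:split}
W_x=3\lambda m_\tau^2+3\lambda Z_\tau+\kappa_\tau,\qquad|\kappa_\tau|\lesssim\tau^{1/2}+L ,
\end{equation}
where $\kappa_\tau=\mu+a+3\lambda C_\tau(0)$ is a constant. Lemma~\ref{lem:Z} and Young's inequality give
\[
3\lambda|\E[Z_\tau v^2]|\le C'\tau^{-1/4}\cE(v)+C'\tau^{1/4}L^2\|v\|^2
\]
with $C'\lesssim1$. We choose $\tau=\max\{1,(2C')^4\}$. The lower bound then follows from $m_\tau^2\ge0$, and the upper bound from Lemma~\ref{lem:m}.

(c) We use \eqref{eq:split} with $\tau=4^k\ge\eps^{-11/6}$, so that $J(\tau)\lesssim J_k$ and $L\lesssim\tau^{1/4}$. Put $\eta=\eps^{1/12}$, which satisfies $\tau^{-1/4}\le\eta^2\le\eta$, and let
\[
[u]=\tau^{1/2}\|u\|+\cE(u)^{1/2},\qquad\{v\}=\|v\|+\eta\,\cE(v)^{1/2}.
\]
Clearly $|\kappa_\tau\E[uv]|\lesssim[u]\{v\}$. Moreover, $N_\tau(u)\lesssim\tau^{-1/4}[u]$ and $N_\tau(v)\lesssim J_k\{v\}$. Lemma~\ref{lem:Z} therefore gives
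\[
|\E[Z_\tau uv]|\lesssim J_k[u]\{v\},\qquad|\E[Z_\tau u^2]|\lesssim\eta^2[u]^2 .
\]
It remains to treat $m_\tau^2$. We have $m_\tau^2\le\phi(x)^2-Z_\tau$ and $\eps^{-5/3}\le\eta^2\tau$, so Lemma~\ref{lem:large} and the last bound give $\E[m_\tau^2u^2]\lesssim\eta^2[u]^2$. Take $A=\eta^2\tau\ge\tau^{1/2}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:m},
\[
\E[m_\tau^2|uv|]\le\E\Big[\Big(1+\frac{m_\tau^2}A\Big)u^2\Big]^{1/2}\,\E\Big[\frac{m_\tau^4\,v^2}{1+m_\tau^2/A}\Big]^{1/2}\lesssim\tau^{-1/2}[u]\cdot\tau^{1/2}\{v\}.
\]
Adding the three contributions gives $|\E[W_xuv]|\lesssim J_k[u]\{v\}$, which is (c).
\end{proof}

\section{Additional proofs}
\subsection{Properties of the grid hierarchy}\label{app:fe}
\begin{proof}[Proof of Lemma~\ref{lem:fe}]
Let $h=h_\ell$. In one dimension the Gram matrix of the hat functions has row sums $h$, and each cell contributes $(h^2-\eps^2)/(6h)\le h/6$ to an off-diagonal entry. Its spectrum therefore lies in $[h/3,h]$. In $d$ dimensions the Gram matrix is a tensor power, which proves the first claim. The second follows because the difference quotients of the hat functions are bounded by $1/h$, and their supports have volume $\mathcal O(h^d)$ and bounded overlap.

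The projection $\cI_\ell$ is a product of $d$ commuting one-dimensional orthogonal projections, and each coordinate part $\Delta_j$ of $\Delta$ satisfies $|\Delta_jw|_2\le|\Delta w|_2$. It thus suffices to prove the last claim for $d=1$. The error $e$ of nodal interpolation vanishes at the coarse nodes and satisfies $\Delta e=\Delta w$ between them. The smallest Dirichlet eigenvalue of $-\Delta$ on a cell is $4\eps^{-2}\sin^2(\pi\eps/(2h))\ge4h^{-2}$. Hence $|w-\cI_\ell w|_2\le|e|_2\le\frac14h^2|\Delta w|_2$.
\end{proof}

\subsection{Upper bounds on the spectral gap}\label{app:V}
\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:V}]
We start with an inequality of Gao \cite{Gao}. Let $P_j=I-Q_j$ be orthogonal projections, and put $f_0=f$ and $f_j=P_jf_{j-1}$. Then $r:=\|f\|^2-\|f_N\|^2=\sum_{j=1}^N\|Q_jf_{j-1}\|^2$ satisfies
\[
r\le2\langle f,f-f_N\rangle=2\sum_j\langle Q_jf,Q_jf_{j-1}\rangle\le2r^{1/2}\Big(\sum_j\|Q_jf\|^2\Big)^{1/2}.
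\]
For the V-cycle, $X_L=M^*M$ with $M=M_0M_1\cdots M_L$. Consequently
\begin{equation}\label{eq:union}
\langle f,(I-X_L)f\rangle\le4\sum_{\ell,i}\|Q_{\ell,i}f\|^2 .
\end{equation}
We take $f=\int\phi$. It has mean zero and $\|f\|^2=R^3\chi\gtrsim R^3$, because $\chi\ge|S_t|_1\ge t^{-1}-Ct^{-3/2}$ for every $t\ge1$.

Fix a hat function $\psi=\psi_{\ell,z}$ and put $h=h_\ell$. Let $\varsigma^2$ be the conditional variance of the coordinate $s=(\phi,\psi)/|\psi|_2^2$ given $\phi$ modulo $\R\psi$. The coordinates of one colour are conditionally independent, $\int\psi=h^3$, and $\pi$ is translation invariant. Hence
\begin{equation}\label{eq:level}
\sum_i\|Q_{\ell,i}f\|^2=R^3h^3\,\E\varsigma^2 .
\end{equation}
If $0\le g\le\psi$, then (C1), \eqref{eq:free1} and Lemma~\ref{lem:S} give, with $t=h^{-2}$,
\begin{equation}\label{eq:lin}
\|(\phi,g)^2\|\le\sqrt3\,(g,S_1\star g)\lesssim t^{-1}|g|_2^2+|S_1-C_t|_\infty|g|_1^2\lesssim h^5 .
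\end{equation}
Since $|\psi|_2^2\ge\int\psi^4\gtrsim h^3$, it follows that $\E\varsigma^2\le\|\varsigma^2\|\le\|s^2\|\lesssim h^{-1}$.

For a second bound, let $\alpha=(\psi,(-\Delta+W)\psi)$. The second derivative of $U$ along the line $\phi+\R\psi$ is a quadratic polynomial with minimum
\[
\alpha_*=\alpha-3\lambda\,(\phi,\psi^3)^2\Big/\int\psi^4 .
\]
The Brascamp--Lieb inequality on this line gives $\alpha_*\varsigma^2\le1$, which is trivially true if $\alpha_*\le0$. By (C1),
\[
\Var(\alpha)\le18\lambda^2(\psi^2,S_1^2\star\psi^2)\lesssim|S_1|_2^2\,|\psi^2|_2^2\lesssim h^3 ,
\]
and by \eqref{eq:lin}, $\|\alpha-\alpha_*\|\lesssim h^2$. Therefore
\[
(\E\alpha)\,\E\varsigma^2\le1+\|\E\alpha-\alpha_*\|\,\|\varsigma^2\|\lesssim1+h^{3/2}h^{-1}\lesssim1 .
\]
The logarithmic counterterm enters through $\E W_x=3\lambda e_1(0)+\mu+6\lambda^2|C_1|_3^3$. By Lemma~\ref{lem:S}, this is $\gtrsim L$ once $L\ge L_0(\lambda,\mu,\bar\chi)$. For such $L$ we have $\E\alpha\gtrsim Lh^3$, and hence $\E\varsigma^2\lesssim(Lh^3)^{-1}$.

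Inserting both bounds on $\E\varsigma^2$ into \eqref{eq:level} and \eqref{eq:union}, we find
\[
\gap(X_L)\lesssim\sum_{\ell=0}^L\min\{4^{-\ell},L^{-1}\}\lesssim\frac{\log(1+L)}L .
\]
For $L<L_0$ this bound follows from $\gap(X_L)\le1$. For $M_L^*M_L$ only the level $\ell=L$ appears in \eqref{eq:union}, and the first bound on $\E\varsigma^2$ gives $\gap(M_L^*M_L)\lesssim\eps^2$.
\end{proof}

\end{document}
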